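\documentclass[]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\GH}{G_{\bH}}
\newcommand{\s}{\sigma}
\newcommand{\media}[1]{\langle #1\rangle}

\begin{document}
\title{Boundary spin correlations of the critical Ising model\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the critical nearest-neighbor Ising model in a half-space of $\Z^d$, $d\ge3$, with free boundary. We prove that the correlation of two boundary spins at distance $r$ lies between $r^{-d}$ and $r^{-(d-1)}$, up to powers of $\log r$. In three dimensions this doubles the decay exponent given by the infrared bound, and shows that boundary spins decorrelate polynomially faster than bulk spins. To the same precision, we express the correlation of any two spins through the bulk and the boundary-to-bulk two-point functions. In particular we obtain the surface scaling law $2\eta_\perp=\eta+\eta_\parallel$, in a form that does not presuppose the existence of the exponents. The proof is non-perturbative. It uses the Pfaffian formula for four boundary spins of a planar model, which survives on every graph as an inequality, together with a displacement of the boundary and a martingale analysis of the backbone expansion.
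\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

At the critical point of a ferromagnet, the spins on a free surface are expected to have critical exponents of their own. For the planar Ising model this can be read off the exact solution. Correlations of boundary spins are Pfaffians \cite{GBK}, and the boundary two-point function decays like $r^{-1}$, whereas the bulk one decays like $r^{-1/4}$ \cite{MW}.

Much of this picture is now known to survive the loss of integrability in two dimensions. Aizenman, Duminil-Copin, Tassion and Warzel \cite{ADTW} showed that the Pfaffian structure re-emerges at criticality for finite-range ferromagnets. Cava, Giuliani and Greenblatt \cite{CGG} computed the scaling limit of the boundary spin correlations, and hence their exponent, for weak finite-range perturbations of the nearest-neighbor model. Conformal universality of bulk correlations under weak perturbations is treated in the recent preprint \cite{OAI}. These works rely on the topology of the plane or on a nearby solvable model.

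Neither is available in three dimensions, which is the case that the theory of surface critical phenomena was built for \cite{BH,Barber,LR,Diehl86}. That theory predicts that the critical two-point function decays with three different powers,
\[
r^{-(d-2+\eta)},\qquad r^{-(d-2+\eta_\perp)},\qquad r^{-(d-2+\eta_\parallel)},
\]
according to whether none, one or both of the spins lie on the boundary. It also predicts the scaling law
\begin{equation}\label{eq:law}
2\eta_\perp=\eta+\eta_\parallel .
\end{equation}
For a free surface (the \emph{ordinary transition}) in $d=3$, simulations give $\eta_\parallel\simeq1.55$ \cite{Has}, while $\eta\simeq0.036$.

Little of this has been proved. The surface phase diagram was studied by Fr\"ohlich and Pfister \cite{FP}, and sharpness of the surface transition was recently obtained in \cite{GLMX}. The effect of a free boundary at criticality has been analyzed in high dimensions, in \cite{CJN} for the Ising model and in \cite{CH,PS} for percolation. In the three-dimensional bulk, $0\le\eta\le1/2$ if $\eta$ exists \cite{FSS,DCP}; see \cite{onearm,screl} for recent progress on one-arm probabilities and bulk scaling relations. For the boundary two-point function in $d=3$, however, the only upper bound we know of is the one inherited from the bulk by Griffiths' inequality. It gives $\eta_\parallel\ge\eta\ge0$, and leaves open whether the boundary exponent differs from the bulk one.

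In this paper we prove \eqref{eq:law} and the bounds $1\le\eta_\parallel\le2-\eta$ in every dimension $d\ge3$.

\paragraph{The model.}
Fix $d\ge3$. We write points of $\Z^d$ as $x=(x_\parallel,x_d)$ with $x_\parallel\in\Z^{d-1}$, and denote by $|x|$ and $|x|_1$ the $\ell^\infty$ and $\ell^1$ norms. The half-space and its boundary are
\[
\bH=\{x\in\Z^d:x_d\ge0\},\qquad\partial\bH=\{x\in\Z^d:x_d=0\},
\]
and $x_d$ is called the \emph{depth} of $x$. For a finite set $\Lambda\subset\Z^d$, the Ising measure $\media{\cdot}_{\beta;\Lambda}$ gives $\s\in\{\pm1\}^\Lambda$ a weight proportional to $\exp(\beta\sum\s_x\s_y)$, where the sum runs over the nearest-neighbor pairs in $\Lambda$. Its limits as $\Lambda\uparrow\Z^d$ and as $\Lambda\uparrow\bH$ are denoted by $\media{\cdot}_{\beta;\Z^d}$ and $\media{\cdot}_{\beta;\bH}$. Unless stated otherwise, $\beta$ is the bulk critical value $\beta_c$.

\paragraph{Boundary spin correlations.}
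Let $G(x,y)=\media{\s_x\s_y}_{\beta_c;\Z^d}$ and $\GH(x,y)=\media{\s_x\s_y}_{\beta_c;\bH}$. For $n\ge0$ set
\[
g(n)=G(0,ne_1),\qquad g_\perp(n)=\GH(0,ne_d),\qquad g_\parallel(n)=\GH(0,ne_1),\qquad h(n)=\frac{g(n)}{g_\perp(n)} .
\]
We say that $\eta$ exists if $g(n)=n^{-(d-2+\eta)+o(1)}$, and likewise for $\eta_\perp$ and $\eta_\parallel$.

The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line. We write $X\preceq_LY$ if $X\le C(\log(3+L))^CY$. We write $X\approx_LY$ if $X\preceq_LY$ and $Y\preceq_LX$.

\paragraph{Main result.}

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\beta=\beta_c$.
\begin{enumerate}
\item[(a)] For every $x\in\partial\bH$ with $|x|\ge3$,
\begin{equation}\label{eq:mainA}
\frac{c}{|x|^{d}\,(\log|x|)^{C}}\le\media{\s_0\s_x}_{\beta_c;\bH}\le\frac{C(\log|x|)^3}{|x|^{d-1}} .
\end{equation}
\item[(b)] For all $x,y\in\bH$, with $r=|x-y|$,
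\begin{equation}\label{eq:mainB}
\media{\s_x\s_y}_{\beta_c;\bH}\ \approx_r\ g(r)\,\frac{h(x_d\wedge r)}{h(r)}\,\frac{h(y_d\wedge r)}{h(r)} .
\end{equation}
In particular, $g(n)\,g_\parallel(n)\approx_ng_\perp(n)^2$.
\end{enumerate}
\end{theorem}

Both powers in \eqref{eq:mainA} are natural. The power $d-1$ is the exact one in $d=2$, and the power $d$ is the one predicted for $d\ge4$. Eq.~\eqref{eq:mainB} is a boundary Harnack principle: seen from far away, a spin at depth $k$ looks like a boundary spin multiplied by $h(k)$.

\begin{corollary}\label{cor:main}
Let $d\ge3$.
\begin{enumerate}
\item[(i)] If two of the exponents $\eta,\eta_\perp,\eta_\parallel$ exist, then so does the third, and
\[
2\eta_\perp=\eta+\eta_\parallel,\qquad1\le\eta_\parallel\le2-\eta .
\]
\item[(ii)] If $d=3$, then $g_\parallel(n)/g(n)\le Cn^{-1/3}(\log n)^4$ for all $n\ge3$.
\item[(iii)] For $\beta<\beta_c$, let $\chi_\beta=\sum_{x\in\Z^d}\media{\s_0\s_x}_{\beta;\Z^d}$. The surface susceptibility satisfies
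\[
\sum_{x\in\partial\bH}\media{\s_0\s_x}_{\beta;\bH}\le C\big(\log(2+\chi_\beta)\big)^4 .
\]
\end{enumerate}
\end{corollary}

Item (ii) says, without any hypothesis, that the boundary and the bulk of the three-dimensional model have different critical behavior. We do not prove that the exponents exist, nor that the bounds on $\eta_\parallel$ are strict in $d=3$, as the simulations indicate.

\paragraph{Overview of the proof and generalizations.}
The upper bound has a short heuristic explanation. Let $\hat\Delta=(d-2+\eta_\parallel)/2$ be the scaling dimension of a boundary spin. A small increase of the boundary couplings acts like a displacement of the boundary, so the boundary energy has dimension $d$ \cite{DD,BC}. On the other hand, the four-point function of any Ising ferromagnet is at least the Pfaffian of its two-point function. Hence two nearby boundary spins produce an even field of dimension at most $2\hat\Delta+1$, the value for a free fermion; compare the bootstrap bound of \cite{Mazac}. Therefore $d\le2\hat\Delta+1$, that is, $\eta_\parallel\ge1$.

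Section~\ref{sec:ineq} collects the known inequalities that we use. In Section~\ref{sec:wall} we make the heuristic argument rigorous, but what it yields is a bound on correlations between a boundary spin and a \emph{deep} spin. To pass to two boundary spins, we must exclude that their correlation is carried by paths that stay close to the boundary. The Simon--Lieb inequality is not enough for this, because it loses a power of the distance. We replace it with a maximum principle, valid on every graph, that loses only a logarithm. This is proved first, in Section~\ref{sec:max}, and it also comes from the Pfaffian inequality. In Section~\ref{sec:corr} we combine the two ingredients.

Theorem~\ref{thm:main} is unchanged if the couplings on the boundary are weakened, or perturbed by a small finite-range ferromagnetic pair interaction (Remark~\ref{rem:walls}). Appendix~\ref{app} contains a low-temperature counterpart of the upper bound: the surface tension dominates the square of the surface magnetization.

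\section{Correlation inequalities}\label{sec:ineq}

In this section we recall the inequalities on which the proof is based: first those valid on any graph, then those due to reflections, and finally the bulk estimates at $\beta_c$.

\subsection{The Pfaffian inequality}

Consider a zero-field Ising model with non-negative couplings on a finite graph, and write $\s_B=\prod_{x\in B}\s_x$. Griffiths' inequalities state that $\media{\s_B}\ge0$ and
\[
\media{\s_B;\s_{B'}}:=\media{\s_B\s_{B'}}-\media{\s_B}\media{\s_{B'}}\ge0 .
\]
Thus correlations increase when a coupling is increased or two vertices are identified. In particular $\GH\le G$, and
\begin{equation}\label{eq:move}
\GH(y,a')\ge\GH(y,a)\,\GH(a,a')\ge(\tanh\beta_c)^{|a-a'|_1}\,\GH(y,a).
\end{equation}

Let $\s'$ be an independent copy of $\s$. By Ginibre's inequality \cite{Gin}, any product of factors $\s_x\pm\s'_x$ has non-negative expectation. Expanding the product $(\s_1+\s'_1)(\s_2-\s'_2)(\s_3+\s'_3)(\s_4-\s'_4)$ gives, for any four vertices, distinct or not,
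\begin{equation}\label{eq:pf}
\media{\s_1\s_2\s_3\s_4}\ge\media{\s_1\s_2}\media{\s_3\s_4}-\media{\s_1\s_3}\media{\s_2\s_4}+\media{\s_1\s_4}\media{\s_2\s_3}.
\end{equation}
Equality holds for cyclically ordered boundary spins of a planar graph \cite{GBK}. An equivalent form is
\begin{equation}\label{eq:wr}
\media{\s_x\s_y;\s_u\s_v}\ge\big|\media{\s_x\s_u}\media{\s_y\s_v}-\media{\s_x\s_v}\media{\s_y\s_u}\big| .
\end{equation}

\subsection{Reflections}

We need the inequality of Messager and Miracle-Sol\'e \cite{MMS} in a form that does not require the domain to be symmetric. The usual proof applies.

\begin{lemma}\label{lem:mms}
Let $\theta$ be the reflection in a hyperplane $\{x_i=m/2\}$ or $\{x_i\pm x_j=m\}$, with $m\in\Z$. Call its two closed sides positive and negative. Suppose that $\theta$ maps every site of $\bH$ on the negative side into $\bH$. Then $\GH(y,a)\le\GH(y,\theta a)$ for all $y\in\bH$ on the positive side and all $a\in\bH$ on the negative side.
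\end{lemma}

\begin{proof}
Work in a finite $\theta$-invariant set, and give coupling $0$ to the edges not contained in $\bH$. Each edge on the positive side then has at least the coupling of its mirror image. For $x$ strictly on the positive side put $s_x=\s_x+\s_{\theta x}$ and $t_x=\s_x-\s_{\theta x}$. Up to a constant, the exponent of the Gibbs weight is a polynomial with non-negative coefficients in these variables and in the spins on the hyperplane. So is $\s_y(\s_{\theta a}-\s_a)$. Every monomial has non-negative mean under the uniform measure, so the claim follows by expanding the exponential.
\end{proof}

The reflections with $i,j<d$ preserve $\bH$. As in the bulk, they give
\begin{equation}\label{eq:par}
\GH(0,(w,z))\le\GH(0,(w',z))\qquad\text{if }w,w'\in\Z^{d-1}\text{ and }|w'|_1\le|w| .
\end{equation}
Next take the hyperplane $\{x_1-x_d=m\}$, with negative side $\{x_1-x_d\ge m\}$. A site $x\in\bH$ on this side is mapped to depth $x_1-m\ge x_d\ge0$, so the lemma applies. The choice $m=a_1-a_d-s$ lets us move a point away from the boundary:
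\begin{equation}\label{eq:raise}
\GH(y,a)\le\GH(y,a-se_1+se_d)\qquad\text{if }s\ge0\text{ and }y_1-y_d\le a_1-a_d-s .
\end{equation}

Finally, let $\bar y=(y_\parallel,-2-y_d)$ be the mirror image of $y$ in the plane $\{x_d=-1\}$. Then
\begin{equation}\label{eq:mirror}
\GH(x,y)\ge G(x,y)-G(x,\bar y),\qquad x,y\in\bH .
\end{equation}
To see this, take a symmetric box and condition on the spins in that plane. The two halves become independent copies of one Ising model in an external field, and the right side of \eqref{eq:mirror} is the mean conditional covariance of $\s_x$ and $\s_y$. By a theorem of Ding, Song and Sun \cite[Corollary 1.3]{DSS}, the covariance of two spins in an arbitrary external field is at most their correlation in zero field.

\subsection{Bulk estimates}

Let $\Lambda_n=\{x\in\Z^d:|x|\le n\}$ and $\chi(n)=\sum_{x\in\Lambda_n}G(0,x)$. For $n\ge1$ let $\bar g(n)=n^{-d}\chi(n)$. We use the following known facts.
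\begin{enumerate}
\item[(B1)] The function $g$ is non-increasing and convex, and $g(|x|_1)\le G(0,x)\le g(|x|)$. This follows from \cite{MMS} and the spectral representation; see \cite[Section 5]{ADC}.
\item[(B2)] $cn^{1-d}\le g(n)\le Cn^{2-d}$ for $n\ge1$ \cite{Simon,FSS}.
\item[(B3)] $\chi(L)/L^2\le C\chi(n)/n^2$ for $1\le n\le L$. This is the sliding-scale infrared bound of Aizenman and Duminil-Copin \cite[Theorem 5.6]{ADC}.
\item[(B4)] $\sum_{|u|=n}\media{\s_0\s_u}_{\beta_c;\Lambda_n}\ge c$ for $n\ge1$ \cite{Simon,Lieb}.
\end{enumerate}
From (B1) and (B3) we get, for $1\le n\le L$,
\begin{equation}\label{eq:gbar}
g(n)\le C\bar g(n),\qquad(n/L)^d\,\bar g(n)\le\bar g(L)\le C(n/L)^{d-2}\,\bar g(n).
\end{equation}
If $|u|=n$, a lattice isometry maps $\Lambda_n$ into $\bH$, with $u$ going to the boundary and $0$ to depth $n$. By \eqref{eq:par}, each term in (B4) is therefore at most $g_\perp(n)$, and
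\begin{equation}\label{eq:perplow}
g_\perp(n)\ge cn^{1-d}.
\end{equation}

\section{Backbone expansion and maximum principle}\label{sec:max}

The Green function of a nearest-neighbor random walk obeys a domination principle: a potential that dominates $G(\cdot,y)$ on a set separating $x$ from $y$ also dominates it at $x$. In this section we show that Ising two-point functions have the same property, up to a logarithm.

Throughout the section, $(\mathcal V,E)$ is a finite connected graph with couplings $J_e>0$, and $t_e=\tanh J_e$. For $F\subset E$, we write $\media{\cdot}_F$ for the zero-field Ising measure on $(\mathcal V,F)$ and $G_F$ for its two-point function. A set $A$ \emph{separates} $x$ from $y$ if every path from $x$ to $y$ meets $A$.

\begin{proposition}\label{prop:max}
Let $A\subset\mathcal V$ separate $x$ from $y$. Let $\mu:\mathcal V\to[0,\infty)$ and $u(v)=\sum_a\mu(a)G_E(a,v)$. If $u(v)\ge G_E(v,y)$ for all $v\in A$, then
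\[
G_E(x,y)\le\big(10+8\log|A|\big)\,u(x).
\]
The same holds for $G$ on $\Z^d$ and for $\GH$ on $\bH$, provided $A$ and the support of $\mu$ are finite.
\end{proposition}

The last assertion follows from the first by using $(1+\varepsilon)\mu$ in large boxes and then letting $\varepsilon\to0$.

\subsection{The exploration}

We use an edge-by-edge version of the backbone expansion of \cite{Aiz,AF}. The high-temperature expansion reads
\[
\media{\s_B}_F=\frac{Z_F(B)}{Z_F(\emptyset)},\qquad Z_F(B)=\sum_{\omega\subset F:\ \partial\omega=B}\ \prod_{e\in\omega}t_e,
\]
where $\partial\omega$ is the set of vertices of odd degree in $\omega$.

Fix an order on $E$. A \emph{history} from $p$ in $F$ is a sequence $\gamma=((p_0,F_0),\dots,(p_n,F_n))$, $n\ge0$, that starts at $(p,F)$ and evolves as follows. For each $k<n$, the first edge of $F_k$ incident to $p_k$ is \emph{tested}. The set $F_{k+1}$ is $F_k$ without this edge, and $p_{k+1}$ is one of the two endpoints of the edge. The edge is \emph{used} if $p_{k+1}\ne p_k$. Note that $F_{k+1}$ is determined by $(p_k,F_k)$.

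We write $(p(\gamma),F(\gamma))$ for the last entry of $\gamma$, and define
\[
w_F(\gamma)=\frac{Z_{F(\gamma)}(\emptyset)}{Z_F(\emptyset)}\prod_{e\text{ used}}t_e .
\]
These weights are multiplicative under concatenation of histories.

A set $\omega\subset F$ is \emph{compatible} with $\gamma$ if the tested edges that belong to $\omega$ are exactly the used ones. The used edges form a walk from $p$ to $p(\gamma)$. Hence, for any $B\subset\mathcal V$,
\begin{equation}\label{eq:cyl}
\frac1{Z_F(\emptyset)}\sum_{\substack{\omega\text{ compatible with }\gamma\\ \partial\omega=\{p\}\triangle B}}\ \prod_{e\in\omega}t_e=w_F(\gamma)\,\media{\s_{p(\gamma)}\s_B}_{F(\gamma)} .
\end{equation}
Call a family $\mathcal S$ of histories from $p$ in $F$ \emph{prefix-free} if no member is an initial segment of another. No $\omega$ is compatible with two members of such a family, so \eqref{eq:cyl} gives
\begin{equation}\label{eq:prefix}
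\sum_{\gamma\in\mathcal S}w_F(\gamma)\,G_{F(\gamma)}(p(\gamma),a)\le G_F(p,a)\qquad\text{for every }a\in\mathcal V .
\end{equation}

Suppose that $\partial\omega=\{p\}\triangle B$, and follow the history compatible with $\omega$. As long as $p_k\notin B$, the vertex $p_k$ has odd degree in $\omega\cap F_k$, so the history can be continued. It must therefore reach $B$. In particular, if $\Gamma_F(p,y)$ denotes the set of histories from $p$ in $F$ that end at their first visit to $y$, then
\begin{equation}\label{eq:total}
\sum_{\gamma\in\Gamma_F(p,y)}w_F(\gamma)=G_F(p,y).
\end{equation}

The next lemma bounds the amount by which the removal of the tested edges lowers the correlation of two other spins.

\begin{lemma}\label{lem:screen}
For all $F\subset E$ and all $p,y,a,v\in\mathcal V$,
\[
\sum_{\gamma\in\Gamma_F(p,y)}w_F(\gamma)\big[G_F(a,v)-G_{F(\gamma)}(a,v)\big]\le2\,G_F(p,a)\,G_F(v,y).
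\]
\end{lemma}

\begin{proof}
Expand $\media{\s_p\s_y\s_a\s_v}_F$, and follow each $\omega$ from $p$ until the first visit to the set $\{y,a,v\}$. Sort the resulting histories by their endpoint, breaking ties arbitrarily if some of the three points coincide. The histories ending at $y$ belong to $\Gamma_F(p,y)$. By \eqref{eq:prefix}, those ending at $a$ have total weight at most $G_F(p,a)$, and those ending at $v$ have total weight at most $G_F(p,v)$. Using \eqref{eq:cyl} and $G_{F(\gamma)}\le G_F$, we find
\[
\media{\s_p\s_y\s_a\s_v}_F\le\sum_{\gamma\in\Gamma_F(p,y)}w_F(\gamma)G_{F(\gamma)}(a,v)+G_F(p,a)G_F(v,y)+G_F(p,v)G_F(a,y).
\]
On the other hand, \eqref{eq:pf} gives
\[
\media{\s_p\s_y\s_a\s_v}_F\ge G_F(p,y)G_F(a,v)-G_F(p,a)G_F(v,y)+G_F(p,v)G_F(a,y).
\]
Comparing the two bounds and using \eqref{eq:total} proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:max}}

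Let $\bP$ be the probability measure $w_E(\gamma)/G_E(x,y)$ on $\Gamma_E(x,y)$. Write $(p_n,F_n)_{0\le n\le T}$ for the random history, and let $\cF_n$ be generated by its first $n\wedge T$ steps. By multiplicativity and \eqref{eq:total}, an initial segment $\gamma$ has probability
\[
w_E(\gamma)\,G_{F(\gamma)}(p(\gamma),y)/G_E(x,y).
\]
Given this segment, the rest of the history has law proportional to $w_{F(\gamma)}$ on $\Gamma_{F(\gamma)}(p(\gamma),y)$.

For $n\le T$ define
\[
u_n(v)=\sum_a\mu(a)\,G_{F_n}(a,v),\qquad M_n=\frac{u_n(p_n)}{G_{F_n}(p_n,y)} .
\]
The functions $u_n$ are non-increasing in $n$, and $u_0=u$. We want a lower bound on $M_0=u(x)/G_E(x,y)$. By \eqref{eq:prefix}, every stopping time $\nu$ satisfies
\begin{equation}\label{eq:super}
\bE[M_\nu\,;\,\nu\le T]\le M_0 .
\end{equation}
By Lemma~\ref{lem:screen} applied in $F_n$, and by the hypothesis on $u$, we have on the event $\{n\le T\}$
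\begin{equation}\label{eq:future}
\bE\big[u_n(v)-u_T(v)\,\big|\,\cF_n\big]\le2M_n\,G_{F_n}(v,y)\le2M_n\,u(v),\qquad v\in A .
\end{equation}

Let $\alpha\le T$ be the first time at which $p_n\in A$, and let $X=p_\alpha$. If $u_\alpha(X)$ is comparable to $u(X)$, then $M_\alpha$ is bounded below and we can use \eqref{eq:super}. If not, $u_n(X)$ has dropped on the way, and we would like to use \eqref{eq:future} with $v=X$. The difficulty is that $X$ is not known at time $n$. We therefore use \eqref{eq:future} for all $v$, with weights that follow the conditional law of $X$.

For $v\in A$ let
\[
\pi_n(v)=\bP(X=v\mid\cF_n),\qquad\lambda_n(v)=\max_{m\le n}\pi_m(v),\qquad N_n=\sum_{v\in A}\lambda_n(v),
\]
and put $\lambda_{-1}=0$, $N_{-1}=0$. Each $\pi_n(v)$ is a martingale with values in $[0,1]$. Doob's maximal inequality gives $\bP(\lambda_T(v)\ge s)\le\min\{1,\pi_0(v)/s\}$. Integrating over $s\in[0,1]$ and summing over $v$,
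\[
\bE[N_T]\le\sum_{v\in A}\pi_0(v)\Big(1+\log\frac1{\pi_0(v)}\Big)\le1+\log|A| .
\]
Set $K=2(1+\log|A|)$ and $\zeta=\alpha\wedge\inf\{n:N_n>K\}$. By Markov's inequality, $\bP(\zeta<\alpha)\le1/2$.

Since $u>0$ on $A$, we can write
\begin{equation}\label{eq:split}
1=\bE\Big[\frac{u_\zeta(X)}{u(X)}\Big]+\bE\Big[\frac{u_0(X)-u_\zeta(X)}{u(X)}\Big]=:I+II .
\end{equation}

\emph{The term $I$.} We have $u_\zeta\le u$ and $u(X)\ge G_{F_\alpha}(X,y)$. By \eqref{eq:super},
\[
I\le\bP(\zeta<\alpha)+\bE[M_\alpha]\le\tfrac12+M_0 .
\]

\emph{The term $II$.} The event $\{n<\zeta\}$ belongs to $\cF_n$. On this event $F_{n+1}$, and hence $u_{n+1}$, is determined by $\cF_n$. Telescoping and conditioning on $\cF_n$ therefore gives
\[
II=\sum_{v\in A}\frac1{u(v)}\,\bE\sum_{n<\zeta}\pi_n(v)\big[u_n(v)-u_{n+1}(v)\big].
\]
We bound $\pi_n(v)$ by $\lambda_n(v)=\sum_{m\le n}[\lambda_m(v)-\lambda_{m-1}(v)]$, exchange the two sums, and use $u_\zeta\ge u_T$. Then \eqref{eq:future} gives
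\begin{align*}
II&\le\sum_{v\in A}\frac1{u(v)}\,\bE\sum_{m<\zeta}\big[\lambda_m(v)-\lambda_{m-1}(v)\big]\big[u_m(v)-u_T(v)\big]\\
&\le2\,\bE\sum_{m<\zeta}(N_m-N_{m-1})\,M_m .
\end{align*}
For $s\ge0$ let $\nu(s)=\inf\{m:N_m>s\}$. This is a stopping time, and $\nu(s)=m$ exactly when $N_{m-1}\le s<N_m$. Since $N_m\le K$ for $m<\zeta$, \eqref{eq:super} gives
\[
II\le2\int_0^K\bE\big[M_{\nu(s)}\,;\,\nu(s)<\zeta\big]\,ds\le2KM_0 .
\]

Inserting both bounds in \eqref{eq:split}, we get $1\le\frac12+(1+2K)M_0$. Thus $1/M_0\le2+4K=10+8\log|A|$. \qed

\section{Displacement of the boundary}\label{sec:wall}

In this section we bound the correlation between a boundary spin and the spins at depth of order $L$, in mean square. For $L\ge2$ let
\[
D_L=\{a\in\bH:|a_\parallel|\le11L,\ L\le a_d\le4L\},\qquad Q(L)=L^{-d}\sum_{a\in D_L}\GH(0,a)^2 .
\]

\begin{proposition}\label{prop:wall}
For all $L\ge2$, we have $Q(L)\le C\,L^{1-d}\,\bar g(L)\log L$.
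\end{proposition}

\subsection{Adding a layer}\label{sec:layer}

Define $\delta=\delta(\beta)>0$ by
\begin{equation}\label{eq:delta}
\tanh\delta=\tanh^2(\beta/2)\,\tanh\beta .
\end{equation}
For $0\le s\le\delta$, let $\media{\cdot}_s$ be the half-space measure in which the boundary edges parallel to $e_1$ have coupling $\beta_c+s$. Let $G_s$ be its two-point function. We claim that
\begin{equation}\label{eq:sandwich}
\GH(x,y)\le G_s(x,y)\le\GH(x+e_d,y+e_d)\le G(x,y).
\end{equation}
Only the middle inequality needs a proof, and we may take $s=\delta$. Start from $\bH$, and join the endpoints of each boundary edge $\{u,u+e_1\}$ by a new path of three edges, with couplings $\beta_c/2,\beta_c,\beta_c/2$. Summing over the new spins produces $\media{\cdot}_\delta$. If instead we identify, for each $u$, the two new vertices adjacent to $u$, we obtain a subgraph of the homogeneous model on $\{x_d\ge-1\}$. The two-point function of that model is $\GH(x+e_d,y+e_d)$, so the claim follows from Griffiths' inequalities.

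Differentiating in $s$ now gives
\begin{equation}\label{eq:ward}
\GH(x+e_d,y+e_d)-\GH(x,y)\ge\int_0^\delta\sum_{u\in\partial\bH}\media{\s_x\s_y;\s_u\s_{u+e_1}}_s\,ds .
\end{equation}
To justify this, differentiate in finite volume, where all terms are non-negative. Keep only those with $u$ in a fixed finite set, pass to infinite volume, and then let the set increase to $\partial\bH$.

\begin{remark}[Other boundary couplings]\label{rem:walls}
Fix a range $R$. Replace the couplings between boundary sites by arbitrary non-negative pair couplings of range $R$ that exceed the original ones by at most $\delta_R$. If $\delta_R>0$ is small, the excess couplings can be routed through the layer $\{x_d=-1\}$ as above, splitting each edge into boundedly many parallel edges. By \eqref{eq:move}, the new two-point function is then at most $(\tanh\beta_c)^{-2}\GH$. Moving both points one step inward and deleting the boundary layer shows that it is at least $(\tanh\beta_c)^2\GH$. Hence Theorem~\ref{thm:main} holds for all these models. A comparison of this kind was used by Diehl \cite{Diehl98}.
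\end{remark}

\subsection{Proof of Proposition~\ref{prop:wall}}

Take $x=ze_d$ and $y=x+re_1$ with $r\ge1$, and write $f_r(z)=\GH(x,y)$. For fixed $s\in[0,\delta]$ and $w\in\Z^{d-2}$, set
\[
\phi(t)=G_s\big(x,(t,w,0)\big),\qquad\Phi(r)=\sum_{t\in\Z}\phi(t)\,\phi(t-r).
\]
By \eqref{eq:sandwich}, (B1) and (B2), we have $\phi(t)\le C/(1+|t|)$. So the sum converges, and $\Phi(r)\le Cr^{-1}\log r$ for $r\ge2$.

Translation invariance along $e_1$ gives $G_s(y,(t,w,0))=\phi(t-r)$. By \eqref{eq:wr},
\begin{align*}
\sum_{t\in\Z}\media{\s_x\s_y;\s_{(t,w,0)}\s_{(t+1,w,0)}}_s&\ge\sum_{t\in\Z}\big[\phi(t)\phi(t+1-r)-\phi(t+1)\phi(t-r)\big]\\
&=\Phi(r-1)-\Phi(r+1).
\end{align*}
The sum of the right side over $1\le r\le R$ telescopes. For $R\ge2$ it is at least
\[
\Phi(0)-\Phi(R)-\Phi(R+1)\ge\sum_{t\in\Z}\GH\big(x,(t,w,0)\big)^2-C\,\frac{\log R}{R}.
\]
We insert this in \eqref{eq:ward}, keeping only the lines with $|w|\le11L$, and sum over $L\le z\le4L$. Since $\GH(x,(t,w,0))=\GH(0,(-t,-w,z))$, we obtain
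\begin{equation}\label{eq:tele}
\delta L^dQ(L)-CL^{d-1}\,\frac{\log R}{R}\le\sum_{r=1}^R\big[f_r(4L+1)-f_r(L)\big].
\end{equation}
Now $f_r(4L+1)\le g(r)$, while $f_r(L)\ge g(r)-g(r\vee L)$ by \eqref{eq:mirror} and (B1). By \eqref{eq:gbar} and $d\ge3$, the right side of \eqref{eq:tele} is at most
\[
\sum_{r=1}^Rg(r\vee L)\le C\bar g(L)\sum_{r=1}^R\min\{1,L/r\}\le CL\,\bar g(L)\log R .
\]
Choose $R=L^{2d}$. Since $\bar g(L)\ge L^{-d}$, the error term on the left of \eqref{eq:tele} is also at most $CL\,\bar g(L)\log L$. This proves the proposition. \qed

\section{Correlation functions}\label{sec:corr}

We now prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. The upper bound in \eqref{eq:mainA} is obtained in Section~\ref{sec:upper}. In Section~\ref{sec:harnack} we prove a Harnack inequality away from the boundary, and in Section~\ref{sec:bhp} we extend it up to the boundary.

\subsection{The upper bound}\label{sec:upper}

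We apply Proposition~\ref{prop:max} to the top and the sides of a box resting on $\partial\bH$. For $L\ge2$ let
\[
A_L=\{v\in\bH:\ |v_\parallel|\le10L,\ v_d\le2L,\text{ with equality in at least one of the two}\}.
\]
The measure $\mu$ will be spread over a neighborhood of $A_L$ whose thickness is proportional to the depth. Let $\varepsilon\in(0,1/4]$ be a constant, fixed in the proof of Lemma~\ref{lem:cloud}, and define
\[
\rho_v=\lfloor\varepsilon(v_d+1)\rfloor,\qquad B_v=\{a:|a-v|\le\rho_v\}\subset\bH,\qquad S_L=\bigcup_{v\in A_L}B_v .
\]
We have $\rho_v\le L$ for $v\in A_L$. Hence
\begin{equation}\label{eq:geom}
S_L\setminus D_L\subset\{a\in\bH:\ 9L\le|a_\parallel|\le11L,\ a_d<L\}.
\end{equation}
Moreover, a point of $S_L$ at depth $z<L$ satisfies $\big||a_\parallel|-10L\big|\le z+1$. There are at most $CL^{d-2}(z+1)$ such points, so
\begin{equation}\label{eq:count}
\sum_{a\in S_L}(a_d+1)^{-2}\le CL^{d-2}\log L .
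\end{equation}

\begin{lemma}\label{lem:cloud}
If $L\ge2$ and $A_L$ separates $p$ from $q$ in $\bH$, then
\[
\GH(p,q)\le\frac{C\log L}{L^{d-2}\,\bar g(L)}\ \max_{v\in A_L}\GH(v,q)\sum_{a\in S_L}\frac{\GH(p,a)}{(a_d+1)^2}.
\]
\end{lemma}

\begin{proof}
Let $v\in A_L$, and write $z=v_d$ and $\rho=\rho_v$. By \eqref{eq:mirror} and (B1),
\[
\sum_{a\in B_v}\GH(v,a)\ge\chi(\rho)-(2\rho+1)^d\,g(z+1).
\]
If $\rho\ge1$, then \eqref{eq:gbar} bounds the last term by $C(\rho/(z+1))^{d-2}\chi(\rho)\le C\varepsilon\chi(\rho)$. We fix $\varepsilon$ so that $C\varepsilon\le1/2$. Then $\sum_{a\in B_v}\GH(v,a)\ge\chi(\rho)/2$, which also holds trivially for $\rho=0$.

By (B3), or by (B2) if $\rho=0$, we have $\chi(\rho)\ge c(\rho+1)^2\chi(L)/L^2$. Also $\rho+1\ge\varepsilon(z+1)$, and $a_d+1\le2(z+1)$ on $B_v$. Therefore
\[
\sum_{a\in S_L}\frac{\GH(v,a)}{(a_d+1)^2}\ge c_0\,\frac{\chi(L)}{L^2}=c_0\,L^{d-2}\bar g(L)\qquad\text{for all }v\in A_L,
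\]
with $c_0=c_0(d)>0$. Now apply Proposition~\ref{prop:max} with $x=p$, $y=q$ and
\[
\mu(a)=\frac{\max_{v\in A_L}\GH(v,q)}{c_0\,L^{d-2}\bar g(L)}\cdot\frac{\mathbf 1_{S_L}(a)}{(a_d+1)^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{eq:mainA}]
We may assume $|x|\ge38$. Put $L=\lfloor|x|/19\rfloor$. We first show that
\begin{equation}\label{eq:far}
\GH(0,a)\le C\sqrt{Q(L)}\qquad\text{if }|a_\parallel|\ge9L\text{ and }a_d\le3L .
\end{equation}
Let $3L\le z\le4L$ and $s=z-a_d$, and let $w\in\Z^{d-1}$ satisfy $|w|_1\le5L$. Using \eqref{eq:par}, then \eqref{eq:raise}, then \eqref{eq:par} again,
\[
\GH(0,a)\le\GH(0,9Le_1+a_de_d)\le\GH\big(0,(9L-s)e_1+ze_d\big)\le\GH(0,(w,z)).
\]
The points $(w,z)$ lie in $D_L$, and there are at least $cL^d$ of them. This proves \eqref{eq:far}.

Apply Lemma~\ref{lem:cloud} with $p=0$ and $q=x$. For $v\in A_L$, \eqref{eq:far} gives $\GH(v,x)=\GH(0,v-x)\le C\sqrt{Q(L)}$. By \eqref{eq:geom}, \eqref{eq:count} and \eqref{eq:far}, the sum over $S_L\setminus D_L$ is at most $CL^{d-2}\sqrt{Q(L)}\log L$. By the Cauchy--Schwarz inequality, the sum over $S_L\cap D_L$ is at most $CL^{d-2}\sqrt{Q(L)}$. Together with Proposition~\ref{prop:wall}, this gives
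\[
\GH(0,x)\le C(\log L)^2\,\frac{Q(L)}{\bar g(L)}\le\frac{C(\log L)^3}{L^{d-1}}.\qedhere
\]
\end{proof}

\subsection{Harnack inequality}\label{sec:harnack}

We first show that $g$ is comparable to its average $\bar g$.

\begin{lemma}\label{lem:reg}
For all $L\ge2$, we have $g(L)\ge c\,\bar g(L)/\log L$.
\end{lemma}

\begin{proof}
Let $n\ge1$. We apply Proposition~\ref{prop:max} in $\Z^d$ with $x=0$, $y=(n+2L)e_1$ and $A=\{v:|v|=2L\}$. Let $\mu$ be the constant $g(n)/\chi(L)$ on the shell $\{L\le|a|\le3L\}$, and zero elsewhere. For $v\in A$ the shell contains $v+\Lambda_L$, so $u(v)\ge g(n)\ge G(v,y)$. Since $G(0,a)\le g(L)$ on the shell, we obtain
\[
g(n+2L)\le C\,\frac{g(L)\log L}{\bar g(L)}\ g(n)\qquad\text{for all }n\ge1 .
\]
By (B2), $g$ does not decay exponentially. So the factor multiplying $g(n)$ is at least $1$.
\end{proof}

Together with \eqref{eq:gbar}, this shows that for each fixed $K$,
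\begin{equation}\label{eq:slow}
g(L')\approx_Lg(L)\approx_L\bar g(L)\qquad\text{if }1\le L\le L'\le KL .
\end{equation}
Here and in Lemma~\ref{lem:harnack} the constants also depend on $K$. In all applications $K$ depends only on $d$.

\begin{lemma}\label{lem:deep}
Let $L\ge2$. If $v,w\in\bH$ satisfy $|v-w|_1\le2L$ and $v_d+w_d\ge|v-w|_1+L/2$, then $g(L)\preceq_L\GH(v,w)$.
\end{lemma}

\begin{proof}
Let $m=|v-w|_1$ and $k=\lceil L/2\rceil$. By \eqref{eq:mirror} and (B1), $\GH(v,w)\ge g(m)-g(m+k)$. Since $g$ is convex, for every integer $j\ge1$ we have
\[
g(m)-g(m+k)\ge\frac{g(m)-g(m+jk)}{j}\ge\frac{g(2L)-g(jk)}{j}.
\]
By Lemma~\ref{lem:reg} and \eqref{eq:gbar}, $g(2L)\ge c\,\bar g(L)/\log L$ and $g(jk)\le C\bar g(L)/j$. Taking $j$ to be a large multiple of $\lceil\log L\rceil$ gives $\GH(v,w)\ge c\,\bar g(L)/(\log L)^2$.
\end{proof}

\begin{lemma}\label{lem:harnack}
Fix $K$, and let $L\ge1$ and $y\in\bH$. Suppose that $a$ and $a'$ are joined by a lattice path of length at most $KL$, all of whose sites have depth at least $L$ and distance at least $L$ from $y$. Then $\GH(y,a)\approx_L\GH(y,a')$.
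\end{lemma}

\begin{proof}
Cutting the path into boundedly many pieces, we may assume $|a-a'|_1\le L$. If $L<4d$, the claim follows from \eqref{eq:move}. Otherwise let $\rho=\lfloor L/(4d)\rfloor$. The set $A=\{v:|v-a|=\rho\}$ separates $y$ from $a$. For $v\in A$ we have $|v-a'|_1\le5L/4$ and $v_d+a'_d\ge7L/4$. Hence \eqref{eq:slow} and Lemma~\ref{lem:deep} give
\[
\GH(v,a)\le g(\rho)\preceq_Lg(L)\preceq_L\GH(v,a').
\]
Proposition~\ref{prop:max}, with $\mu$ supported at $a'$, yields $\GH(y,a)\preceq_L\GH(y,a')$. Exchanging $a$ and $a'$ gives the converse.
\end{proof}

Applying the lemma with $y=0$ along the vertical axis, and using \eqref{eq:slow}, we obtain
\begin{equation}\label{eq:slowh}
h(L')\approx_Lh(L)\qquad\text{if }1\le L\le L'\le KL .
\end{equation}

\subsection{Boundary Harnack principle}\label{sec:bhp}

\begin{lemma}\label{lem:bhp}
If $L\ge0$ and $y\in\bH$ satisfy $|y|\ge20L$, then $\GH(y,Le_d)\approx_Lh(L)\,\GH(y,0)$.
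\end{lemma}

\begin{proof}
For $L\le1$ use \eqref{eq:move}. Let $L\ge2$ and $x=Le_d$, and consider the box
\[
U=\{a:\ |a_\parallel|\le12L,\ \lceil L/2\rceil\le a_d\le4L\}\supset D_L .
\]
Lemma~\ref{lem:harnack} at scale $\lceil L/2\rceil$, applied with each of the two sources $0$ and $y$, gives
\begin{equation}\label{eq:inU}
\GH(0,a)\approx_Lg_\perp(L)\quad\text{and}\quad\GH(y,a)\approx_L\GH(y,x)\qquad\text{for all }a\in U .
\end{equation}

\emph{Upper bound.} The set $A=\{v:|v-x|=\lfloor L/2\rfloor\}$ lies in $U$ and separates $y$ from $x$. For $v\in A$, \eqref{eq:slow} and \eqref{eq:inU} give
\[
\GH(v,x)\preceq_Lg(L)\preceq_Lh(L)\,\GH(v,0).
\]
Proposition~\ref{prop:max}, with $\mu$ supported at $0$, yields $\GH(y,x)\preceq_Lh(L)\GH(y,0)$.

\emph{Lower bound.} We claim that the upper bounds in \eqref{eq:inU} hold for all $a\in S_L$. It is enough to consider $a\in S_L\setminus D_L$. By \eqref{eq:geom}, the point $a-Le_1+Le_d$ lies in $U$. So we only need to check the condition in \eqref{eq:raise}, with $s=L$, for each source. In each case we may first apply a symmetry of $\bH$ fixing $0$, since such symmetries preserve $S_L$, $D_L$ and $x$.
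\begin{itemize}
\item For the source $0$, arrange that $a_1=|a_\parallel|\ge9L$. Then $a_1-a_d-L\ge0$.
\item For the source $y$, arrange that $y_1=-|y_\parallel|$. Then $y_1-y_d\le-20L\le a_1-a_d-L$.
\end{itemize}
This proves the claim. Now apply Lemma~\ref{lem:cloud} with $p=y$ and $q=0$. Since $A_L\subset S_L$, the claim together with \eqref{eq:count} and \eqref{eq:slow} gives
\[
\GH(y,0)\preceq_L\frac{g_\perp(L)}{g(L)}\,\GH(y,x)=\frac{\GH(y,x)}{h(L)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
If $r<100$, both sides of \eqref{eq:mainB} are bounded above and below by positive constants. Otherwise let $k=\lfloor r/50\rfloor$, and set
\[
x'=(x_\parallel,x_d\vee k),\qquad y'=(y_\parallel,y_d\vee k).
\]
If $x_d<k$, then $y$ is at distance at least $r-k\ge20k$ from $(x_\parallel,0)$. Lemma~\ref{lem:bhp}, used with $L=x_d$ and with $L=k$, then compares $\GH(x,y)$ with $\GH(x',y)$. We treat $y$ in the same way, using $r-2k\ge20k$. The result is
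\[
\GH(x,y)\approx_r\frac{h(x_d\wedge k)}{h(k)}\,\frac{h(y_d\wedge k)}{h(k)}\,\GH(x',y').
\]
By \eqref{eq:slowh}, we may replace $k$ by $r$ in the two fractions. It remains to show that $\GH(x',y')\approx_rg(r)$.

The upper bound follows from $\GH\le G$, (B1) and \eqref{eq:slow}. For the lower bound, assume by symmetry that $x'_d\ge y'_d$. Join $x'$ to $y'+ke_d$ by moving $k$ steps in the direction $e_d$, then parallel to the boundary, and then in the direction $-e_d$. This path has length at most $Ck$. Its sites have depth at least $k$ and distance at least $k$ from $y'$. By \eqref{eq:slow} and Lemmas~\ref{lem:deep} and~\ref{lem:harnack},
\[
g(r)\preceq_r\GH(y',y'+ke_d)\preceq_r\GH(y',x').
\]
This proves \eqref{eq:mainB}. For $x,y\in\partial\bH$, its right side equals $g_\perp(r)^2/g(r)$, because $h(0)=1$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:mainA}]
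Let $r=|x|$. By part (b), $\GH(0,x)\approx_rg_\perp(r)^2/g(r)$. By \eqref{eq:perplow} and (B2), this ratio is at least $c\,r^{2-2d}\,r^{d-2}=c\,r^{-d}$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:main}}

\emph{(i)} The existence of the third exponent and the scaling law follow from $g\,g_\parallel\approx_ng_\perp^2$. The upper bound in \eqref{eq:mainA} gives $\eta_\parallel\ge1$. Eq.~\eqref{eq:perplow} gives $\eta_\perp\le1$, which is the same as $\eta_\parallel\le2-\eta$.

\medskip
\emph{(ii)} For $d=3$ and large $n$, Duminil-Copin and Panis \cite[Theorem 1.3]{DCP} proved that
\[
g(n)\ge c\Big(\chi(4n)+n\sum_{k=0}^{4n}(k+2)\,g(k)\Big)^{-1}.
\]
Let $Y=\chi(4n)$, so that $1\le Y\le Cn^2$. By (B2) and \eqref{eq:gbar}, $(k+2)g(k)\le C\min\{1,Y/k^2\}$ for $1\le k\le4n$. The sum over $k$ is therefore at most $C\sqrt Y$, and $g(n)\ge c/(n\sqrt Y)$. By (B3) and Lemma~\ref{lem:reg}, $Y\le Cn^3g(n)\log n$. Hence
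\[
g(n)\ge c\,n^{-5/3}(\log n)^{-1/3}.
\]
Comparing this with \eqref{eq:mainA} proves (ii).

\medskip
\emph{(iii)} There is an $n$ with $1\le n\le\lceil2\chi_\beta\rceil$ such that $\sum_{|v|=n}\media{\s_0\s_v}_{\beta;\Z^d}\le1/2$. Simon's inequality \cite{Simon} states that $\media{\s_0\s_x}\le\sum_{|v|=n}\media{\s_0\s_v}\media{\s_v\s_x}$ for $|x|\ge n$. Iterating it gives
\[
\media{\s_0\s_x}_{\beta;\bH}\le\media{\s_0\s_x}_{\beta;\Z^d}\le2^{-\lfloor|x|/n\rfloor}.
\]
So the boundary sites with $|x|>n^2$ contribute at most $C$ to the surface susceptibility. By monotonicity in $\beta$ and \eqref{eq:mainA}, the remaining sites contribute at most $C(\log(2+n))^4$. \qed

\appendix
\section{Surface magnetization and surface tension}\label{app}

In this appendix we apply the comparison of Section~\ref{sec:layer} to an interface that meets the boundary at a right angle. Here $d\ge2$ and $\beta>0$ are arbitrary.

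The surface magnetization $m_1(\beta)$ is the decreasing limit of $\media{\s_0}$ in $\Lambda_n\cap\bH$, with free boundary condition on $\partial\bH$ and plus boundary condition on the other faces. The surface tension is
\[
\tau(\beta)=\lim_{n\to\infty}(2n+1)^{1-d}\log\big(Z^{+}_{\Lambda_n}/Z^{\pm}_{\Lambda_n}\big).
\]
Here $Z^+$ has plus boundary condition, while $Z^\pm$ has boundary spins $+1$ where $x_1\ge0$ and $-1$ where $x_1<0$.

\begin{proposition}\label{prop:tension}
With $\delta(\beta)$ as in \eqref{eq:delta}, we have $\tau(\beta)\ge2\,\delta(\beta)\,m_1(\beta)^2$.
\end{proposition}

In terms of the exponents defined by $m_1\sim(\beta-\beta_c)^{\beta_1}$ and $\tau\sim(\beta-\beta_c)^{\mu}$, this says $\beta_1\ge\mu/2$. Equality holds in $d=2$. The last step of the proof is the telescoping argument that Bricmont, Lebowitz and Pfister \cite{BLP} used for the bulk magnetization.

\begin{proof}
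For $-n\le k\le n$, consider the box $\Lambda_n\cap\{x_d\ge k\}$ with a free bottom face. Attach every other outgoing edge to one of two extra vertices: to $\mathfrak a$ if its outer endpoint has $x_1\ge0$, and to $\mathfrak b$ otherwise. Let
\[
W_k=\log(Z^{++}/Z^{+-})=2\tanh^{-1}\media{\s_{\mathfrak a}\s_{\mathfrak b}},
\]
where the superscripts are the values of $\s_{\mathfrak a}$ and $\s_{\mathfrak b}$. By Griffiths' inequalities, $W_n\ge0$ and $W_{-n}\le\log(Z^+_{\Lambda_n}/Z^\pm_{\Lambda_n})$.

The bottom face consists of $(2n+1)^{d-2}$ lines parallel to $e_1$. Together with its two end edges, each line is a path from $\mathfrak b$ to $\mathfrak a$. Let $W_k(s)$ be the value of $W_k$ after the couplings along these paths have been increased by $s$. The construction of Section~\ref{sec:layer} gives $W_{k-1}\ge W_k(\delta)$. For an end edge the new path has only two edges, with couplings $\beta/2$ and $\beta$, and its effective coupling exceeds $\delta$.

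Let $m_u$ and $m'_u$ be the magnetizations at $u$ in the states $++$ and $+-$. Write \eqref{eq:wr} with $x=\mathfrak a$ and $y=\mathfrak b$, and condition on $\s_{\mathfrak a}$ and $\s_{\mathfrak b}$. This gives
\[
\media{\s_u\s_v}^{++}-\media{\s_u\s_v}^{+-}\ge|m_um'_v-m'_um_v|=m_um_v\Big|\frac{m'_v}{m_v}-\frac{m'_u}{m_u}\Big| .
\]
On each path we have $m_u\ge m_1(\beta)$ by Griffiths' inequalities, and the ratio $m'/m$ goes from $-1$ at $\mathfrak b$ to $1$ at $\mathfrak a$. Summing over the edges of all paths, we get $W_k'(s)\ge2m_1(\beta)^2(2n+1)^{d-2}$. Hence
\[
W_{k-1}-W_k\ge2\,\delta\,m_1(\beta)^2\,(2n+1)^{d-2}.
\]
Summing over $k$ and letting $n\to\infty$ proves the proposition.
\end{proof}

\end{document}
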